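\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{mainapp}{Main Application}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BS}{Brian\c{c}on-Skoda}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\sC}{\mathsf C}
\newcommand{\bD}{\mathbf D}
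\newcommand{\RG}{\mathbb R\Gamma}
\newcommand{\Lo}{\otimes^{\mathbb L}}
\newcommand{\uf}{\underline f}
\newcommand{\ux}{\underline x}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hdeg}{hdeg}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\title{Effective Brian\c{c}on-Skoda and Artin-Rees theorems for singular rings and uniformity beyond excellence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $J$ be an $n$-generated ideal of a Noetherian local ring $R$. The derived \BS{} theorem of Ma, McDonald, R.G.\ and Schwede gives $\overline{J^{n+k-1}}\subseteq J^k$ when $R$ is pseudo-rational. We find explicit corrections to the exponent for general singularities, in every characteristic. If $R$ is Cohen-Macaulay of multiplicity $e$, then $(\overline J)^{n+k+e-2}\subseteq J^k$. If moreover $\widehat R$ has a reduced curve section with delta invariant $\delta$, then $\overline{J^{n+k-1+\delta}}\subseteq J^k$. We also show that $d+e-1$ is a uniform Artin-Rees number for $N\subseteq M$ whenever $M/N$ is Cohen-Macaulay of dimension $d\geq1$ and multiplicity $e$. All three bounds are sharp, and there are explicit versions without the Cohen-Macaulay hypothesis.

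As an application, the uniform Artin-Rees theorem holds in every J-2 ring of finite dimension, and the uniform \BS{} theorem holds in such a ring exactly when its local rings are analytically unramified.
\end{abstract}

\maketitle

\section{Introduction}

Let $J=(f_1,\dots,f_n)$ be an ideal of a Noetherian ring $R$. When $R$ is regular, the \BS{} theorem \cite{BS,LS} says that
\[
\overline{J^{n+k-1}}\subseteq J^k
\]
for every $k\geq 1$. Extending work of Lipman-Teissier \cite{LT} and Aberbach-Huneke \cite{AH}, Ma, McDonald, R.G.\ and Schwede \cite{MMRS} obtained the same containment for all pseudo-rational rings. Their main theorem is valid over any ring. It states that $\overline{J^{n+k-1}}$ maps to zero in $L^k(\uf)\otimes\RG(Y,\cO_Y)$, where $L^k(\uf)$ is the Buchsbaum-Eisenbud complex and $Y$ is a suitable blowup. This becomes a containment of ideals once the factor $\RG(Y,\cO_Y)$ is removed, which can be done when $R\to\RG(Y,\cO_Y)$ splits. Our goal is to remove that factor when there is no splitting, at an explicit cost in the exponent.

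That some uniform cost suffices is the content of Huneke's uniform \BS{} theorem \cite{Hun}. Together with his uniform Artin-Rees theorem, it was extended to quasi-excellent rings of finite dimension in \cite{MMRS}. These theorems give no value for the constants, and Huneke asked for one in terms of invariants of the ring, see \cite[Remark 4.14]{Hun} and \cite{ASS}. Beyond pseudo-rational rings, values are known for Du Bois and $F$-pure singularities and their relatives \cite{MMRS,WZ} and for plane branches \cite{Szn}. Diembeck \cite{Die} proved that $(\overline{J^{n+k-1}})^{\mu}\subseteq J^k$ in a reduced ring, where $\mu$ is a descendability index, which he computed to be the multiplicity for plane curves. Explicit uniform Artin-Rees numbers are known in dimension one \cite{PV,Str}, and Luo-Polstra \cite{LP} gave one for a principal ideal in terms of its $F$-pure threshold. For non-reduced rings see \cite{CJ} and the work of Katz-Polstra cited in \cite{MMRS}.

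We use the following invariants, all computed after completion. Let $(R,\m)$ be complete local with normalized dualizing complex $\omega_R^\bullet$. Put $\bD=\mathbb R\Hom_R(-,\omega_R^\bullet)$ and $K^j(M)=H^{-j}(\bD M)$. Since $\dim K^j(M)\leq j$, we can set $\beta(0)=0$ and, for a finitely generated $M\neq0$ of dimension $d$ and multiplicity $e(M)$, define recursively
\[
\epsilon(M)=\sum_{j<d}\beta\big(K^j(M)\big),\qquad \beta(M)=e(M)+\max\{d,1\}-1+\epsilon(M).
\]
Thus $\epsilon(M)=0$ exactly when $M$ is Cohen-Macaulay. The recursion is modeled on the homological degree of Vasconcelos \cite{Vas}, and $\beta(M)\leq\hdeg(M)+\binom d2$ by Remark~\ref{rem.hdeg}. If $R$ is reduced and equidimensional of dimension $d\geq1$, we also put
\[
\sigma(R)=\sup_Y\ \inf_{x_1,\dots,x_{d-1}\in\m}\ \ell\Big(\omega_R\big/\big(\Gamma(Y,\omega_Y)+(x_1,\dots,x_{d-1})\omega_R\big)\Big),
\]
where $Y$ runs over the blowups of ideals containing a nonzerodivisor.

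\begin{mainthm}[Theorems \ref{thm.reduced} and \ref{thm.sharp}, Corollaries \ref{cor.delta} and \ref{cor.AR}]
Let $R$ be a Noetherian local ring, let $J=(f_1,\dots,f_n)$, and let $n,k\geq1$.
\begin{enumerate}[\rm(a)]
\item If $\widehat R$ is reduced and equidimensional of positive dimension, then $\sigma(R)<\infty$ and
\[
\overline{J^{\,n+k-1+\sigma(R)+\epsilon(R)}}\subseteq J^k .
\]
\item If $R$ is Cohen-Macaulay of multiplicity $e$, then the map $(\overline J)^{n+k+e-2}\to L^k(\uf)$ is zero in the derived category. In particular,
\[
(\overline J)^{\,n+k+e-2}\subseteq J^k.
\]
\item With no hypothesis on $R$, we have $(\overline J)^{\,k+\beta(R)}\subseteq J^k$.
\end{enumerate}
\end{mainthm}

Both corrections in (a) vanish when $\widehat R$ is pseudo-rational, so for such rings (a) is the containment of \cite[Theorem 3.12]{MMRS}. Parts (b) and (c) allow nilpotents. They concern powers of $\overline J$, and this is unavoidable: by Example~\ref{ex.delta}, no function of the dimension and multiplicity controls the closures $\overline{J^m}$, even for double points. These are controlled instead by a classical invariant of curves.

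\begin{corA}[Corollary \ref{cor.delta}]
Let $R$ be a Cohen-Macaulay local ring of dimension $d$. Suppose $C=\widehat R/(x_1,\dots,x_{d-1})$ is reduced of dimension one, with normalization $\overline C$, and put $\delta=\ell_C(\overline C/C)$. Then
\[
\overline{J^{\,n+k-1+\delta}}\subseteq J^k
\]
for every $n$-generated ideal $J$ and every $k\geq1$.
\end{corA}

The method also produces an Artin-Rees number that depends only on the quotient module.

\begin{thmB}[Corollary \ref{cor.AR}]
Let $N\subseteq M$ be finitely generated modules over a Noetherian local ring and put $h=\beta(M/N)$. Then
\[
I^{k+h}M\cap N\subseteq I^kN
\]
for every ideal $I$ and every $k\geq1$. If $M/N$ is Cohen-Macaulay of dimension $d\geq1$ and multiplicity $e$, then $h=d+e-1$.
\end{thmB}

The exponents in part (b), in Corollary A and in the Cohen-Macaulay case of Theorem B are optimal for all values of the parameters, see Examples~\ref{ex.mult}, \ref{ex.delta} and \ref{ex.AR}.

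Explicit local constants can be followed across $\Spec R$. Recall that $R$ is J-2 if every $R$-algebra of finite type has open regular locus, and quasi-excellent if in addition its formal fibers are geometrically regular. The following result contains \cite[Corollaries 5.4 and 5.6]{MMRS}, which settled Huneke's conjectures, and shows that regularity of the formal fibers is not needed.

\begin{mainapp}[Theorems \ref{thm.UAR} and \ref{thm.UBS}]
Let $R$ be a J-2 ring.
\begin{enumerate}[\rm(a)]
\item If $\dim R<\infty$ and $N\subseteq M$ are finitely generated, there is an $h$ with $I^{k+h}M\cap N\subseteq I^kN$ for all $I$ and $k$.
\item There is an $h$ with $\overline{I^{k+h}}\subseteq I^k$ for all $I$ and $k$ if and only if $\dim R<\infty$ and every local ring of $R$ is analytically unramified.
\end{enumerate}
\end{mainapp}

For maximal ideals $I$, results like (a) go back to Duncan-O'Carroll \cite{DO}, and an example of Eisenbud-Hochster \cite{EH} shows that (a) fails for general Noetherian rings. We also make the theorem of Aberbach-Hosry-Striuli on syzygies \cite{AHS} effective and global, see Corollary~\ref{cor.Tor}.

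\subsection{Strategy of the proof and its sources}
The main new step is Theorem~\ref{thm.key}: if $B$ is unmixed of multiplicity $e$ and $X$ is the blowup of $I$, then $I^{e-1}\omega_B\subseteq\Gamma(X,\omega_X)$. For $e=1$ this is the pseudo-rationality of regular rings, which is proved in \cite{LT} by quadratic transforms along a valuation. We blow up parameter ideals instead, and a length count replaces Zariski's termination argument. Dualizing, as Kov\'acs does in \cite{Kov}, gives a substitute for the missing splitting. We then apply the main theorem of \cite{MMRS}, which is an input here and is not reproved. (It also covers non-Noetherian rings, which we do not treat, and it gives a better exponent than ours for birational derived splinters that are not Cohen-Macaulay.)

Our bound on $\sigma$ adapts the restriction arguments for big Cohen-Macaulay test modules in \cite{MS}. The globalization uses generic normal flatness, as in \cite{Ben,DJKN}, and a theorem of Lyu \cite{Lyu} on dualizing complexes. The hypercovers and weak local uniformization of \cite{MMRS} do not appear.

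\section{Canonical modules of blowups}

In this section we compare the canonical module of a ring with that of a blowup. Throughout the paper, only ideals that locally contain a nonzerodivisor are blown up. A module is \emph{unmixed} if all of its associated primes have the same dimension.

\subsection{Models and duality}
Let $(R,\m)$ be a complete local ring. We use standard facts from duality theory \cite{Har}. For $M$ finitely generated of dimension $d$, we have $\dim K^j(M)=j$ if and only if $M$ has an associated prime of dimension $j$. The module $K^d(M)$ is unmixed of dimension $d$ and multiplicity $e(M)$. It is the lowest cohomology of $\bD(M)$, so there is a canonical map
\[
\iota_M\colon K^d(M)\to\bD(M)[-d].
\]

Let $B$ be an unmixed quotient of $R$ of dimension $d$. A \emph{model} is a scheme $Z$ obtained from $\Spec B$ by finitely many blowups and passages to the spectrum of a local ring. It has a dualizing complex $\omega_Z^\bullet$ induced by $\omega_R^\bullet$, whose lowest cohomology sheaf is $\omega_Z=\mathcal H^{-d}(\omega_Z^\bullet)$. We recall three facts.
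\begin{enumerate}[(D1)]
\item A model has no embedded points, its generic points are among those of $\Spec B$, and its local rings are equidimensional. If $Z'\to Z$ is a blowup and $z'\mapsto z$, then $\dim\cO_{Z,z}=\dim\cO_{Z',z'}+\trdeg(\kappa(z')/\kappa(z))$.
\item The sheaf $\omega_Z$ is $(S_2)$ with full support. Hence a rational section of $\omega_Z$, for instance an element of $\omega_B$, is a global section as soon as it is regular at every point of codimension one.
\item For a blowup $g\colon Z'\to Z$, the trace $g_*\omega_{Z'}\to\omega_Z$ is injective and is the identity on rational sections.
\end{enumerate}
We write $W_Z=\Gamma(Z,\omega_Z)$. If $\pi\colon X\to\Spec B$ is a blowup with exceptional divisor $E$ and $G$ is a $B$-module, then $G_X$ denotes $\pi^*G$ modulo its $E$-torsion.

Let $G$ be a finitely generated $B$-module and $N$ a finitely generated $R$-module. As $\omega_B^\bullet[-d]$ has no cohomology in negative degrees, adjunction gives
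\[
\Hom_{D(R)}\big(G,\bD(N)[-d]\big)=\Hom_{D(B)}\big(G\Lo_RN,\omega_B^\bullet[-d]\big)=\Hom_B(G\otimes_RN,\omega_B).
\]
So a map $\phi\colon G\to\bD(N)[-d]$ is the same thing as a pairing $G\otimes_RN\to\omega_B$.

\begin{lemma}\label{lem.dual}
If the pairing attached to $\phi$ takes values in $W_X$, then $\phi$ factors in $D(R)$ through $G\to\RG(X,G_X)$.
\end{lemma}
\begin{proof}
The pairing induces $\pi^*G\otimes_RN\to\omega_X$. This factors through $G_X\otimes_RN$, because $\omega_X$ has no $E$-torsion. The composition
\[
\RG(X,G_X)\Lo_RN\to\RG(X,\omega_X)\to\RG(X,\omega_X^\bullet)[-d]\to\omega_B^\bullet[-d]
\]
is adjoint to a map $\RG(X,G_X)\to\bD(N)[-d]$. Its restriction to $G$ has the same pairing as $\phi$, so it equals $\phi$.
\end{proof}

\subsection{Chains of local rings along a valuation}
Let $V$ be a discrete valuation ring with valuation $v$. A \emph{chain} is a sequence $B_0\to B_1\to\cdots$ of local homomorphisms of Noetherian local rings $(B_i,\m_i,\kappa_i)$, with compatible local homomorphisms $B_i\to V$ and ideals $\q_i\subseteq\m_i$, such that $\q_0V\neq0$ and
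\[
\q_iB_{i+1}\text{ is principal},\qquad \q_iB_{i+1}\subseteq\q_{i+1},\qquad \m_{i+1}=\m_iB_{i+1}+\q_{i+1}.
\]
We put $\kappa_\infty=\bigcup_i\kappa_i$, a subfield of the residue field $\kappa(V)$.

\begin{lemma}\label{lem.chain}
Given a chain, let $\fc\subseteq\fb$ be ideals of $B_0$ with $\fb V\neq0$ and $\ell(\fb/(\fc+\q_0\fb))\leq s<\infty$. Suppose $f,g\in B_0$ satisfy $v(f)=v(g)<\infty$ and
\[
v(\fb)+s\,v(f)<v(\fc).
\]
Then the residue of $f/g$ in $\kappa(V)$ is algebraic over $\kappa_\infty$.
\end{lemma}
\begin{proof}
Put $M_i=(\fb/\fc)\otimes_{B_0}B_i/\q_i$. Then $M_{i+1}=M_i\otimes_{B_i}B_{i+1}/\q_{i+1}$, and $\kappa_i\otimes_{B_i}B_{i+1}/\q_{i+1}=\kappa_{i+1}$. Hence $\ell_{B_i}(M_i)\leq s$ for all $i$.

Let $B_\infty=\varinjlim B_i$, a local ring in which an element is a unit exactly when its value is zero. The ideals $\q_iB_\infty$ are principal and increasing, and their values are finite. So they are eventually equal to one ideal $tB_\infty$, with $0<v(t)<\infty$. The $B_\infty$-module $\varinjlim M_i$ has length at most $s$. Indeed, a list of $s+1$ elements, none in the span of its predecessors, would come from such a list in some $M_i$. Therefore $\fb B_\infty/(\fc B_\infty+t\fb B_\infty)$ has length at most $s$.

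Set $\nu=v(\fb)+s\,v(f)$, $\fb_j=\{b\in\fb B_\infty : v(b)>j\}$ and $M=\fb B_\infty/\fb_\nu$. Since $\fc B_\infty\subseteq\fb_\nu$, we have $\ell(M/tM)\leq s$. A power of $t$ kills $M$, so $M$ has finite length and
\[
\sum_{\nu-v(t)<j\leq\nu}\dim_{\kappa_\infty}\fb_{j-1}/\fb_j=\ell(0:_Mt)=\ell(M/tM)\leq s.
\]
Pick $b\in\fb$ with $v(b)=v(\fb)$. For each $0\leq i\leq s$ there is an $m_i\geq0$ with $\nu-v(t)<v(bf^it^{m_i})\leq\nu$. By the display, the initial forms of these $s+1$ elements in the domain $\gr V$ are linearly dependent over $\kappa_\infty$. Writing $^*$ for initial forms, we see that $f^*$ is algebraic over $\kappa_\infty(t^*)$. The same holds for $g^*$, and hence for $f^*/g^*\in\kappa(V)$. As $t^*$ is transcendental over $\kappa(V)$, the lemma follows.
\end{proof}

\subsection{The multiplicity bound}
Blowing up a parameter ideal changes neither the canonical module nor the multiplicity.

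\begin{lemma}\label{lem.param}
Let $(A,\m_A,\kappa)$ be a local ring of a model, of dimension $r\geq2$, and let $Z$ be the blowup of a parameter ideal $\q\subseteq A$.
\begin{enumerate}[\rm(a)]
\item $W_Z=\omega_A$.
\item If $z\in Z$ lies over $\m_A$, then $A'=\cO_{Z,z}$ has a parameter ideal $\q'\supseteq\q A'$ with $\m_{A'}=\m_AA'+\q'$ and $e(\q')=e(\q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The scheme $Z$ is closed in $\mathbb P^{r-1}_A$. So $H^{r-1}(Z,\cO_Z)$ is a quotient of $H^{r-1}(\mathbb P^{r-1}_A,\cO)=0$, and there is no higher cohomology. Thus the cone $\sC$ of $A\to\RG(Z,\cO_Z)$ has cohomology of finite length, in degrees $\leq r-2$. Its dual $\sC^\vee$ with respect to the normalized dualizing complex of $A$ lives in degrees $\geq2-r$. Grothendieck duality now gives an exact sequence $W_Z\to\omega_A\to H^{1-r}(\sC^\vee)=0$.

(b) Parameters are analytically independent, so the closed fiber of $Z$ is $\mathbb P^{r-1}_\kappa$. This is the reduction of the exceptional divisor $E=\Proj\gr_\q A$. If $\zeta$ is its generic point, then $\ell(\cO_{E,\zeta})=e(\q)$ by the associativity formula. Write $\q A'=tA'$, let $\underline y$ lift a regular system of parameters of $A'/\m_AA'$, and set $\q'=(t,\underline y)$. Since $t$ is a nonzerodivisor, $e(\q')=e(\underline y;\cO_{E,z})=\ell(\cO_{E,\zeta})$, again by associativity.
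\end{proof}

\begin{theorem}\label{thm.key}
Let $B$ be an unmixed complete local ring of multiplicity $e$ with infinite residue field, and let $X$ be the blowup of an ideal $I\subseteq B$. Then
\[
I^{e-1}\omega_B\subseteq W_X.
\]
\end{theorem}
\begin{proof}
Note that all residue fields of all models are infinite. Suppose $w\in I^{e-1}\omega_B$ is not in $W_X$. We will construct, for each $i\geq0$, a local ring $B_i$ of a model, a parameter ideal $\q_i\subseteq B_i$, and a point $\xi_i$ on the blowup $X_i$ of $IB_i$, such that
\begin{enumerate}[(1)]
\item $e(\q_i)\leq e$ and $w\in I^{e-1}\omega_{B_i}$;
\item $\xi_i$ has codimension one and lies over the closed point, and $w$ is not regular at $\xi_i$.
\end{enumerate}
By (D2), $w$ fails to be regular at some point $\xi_0\in X$ of codimension one. Let $B_0$ be the localization of $B$ at the image of $\xi_0$. The multiplicity of a complete equidimensional ring does not increase under localization \cite[(40.1)]{Nag}. So we may take for $\q_0$ a minimal reduction of the maximal ideal of $B_0$.

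\emph{Conditions (1) and (2) force $\dim B_i\geq2$.} Otherwise $B_i$ is Cohen-Macaulay of dimension one and multiplicity at most $e$, so each of its ideals is generated by $e$ elements. By the Eakin-Sathaye theorem \cite{ES}, if the residue field is infinite and $\fa^e$ is generated by $e$ elements, then $\fa^e=g\fa^{e-1}$ for some $g\in\fa$. Apply this to $\fa=IB_i$. Then $X_i=\Spec B'$, where $B'=B_i[\fa/g]$ is finite over $B_i$, and $B'\fa^{e-1}=\fa^{e-1}$. Hence $B'w\subseteq\omega_{B_i}$. This says that $w\in\Hom_{B_i}(B',\omega_{B_i})=\omega_{B'}$, contrary to (2).

\emph{The inductive step.} Let $Z$ be the blowup of $\q_i$ and $X'$ the blowup of $\q_iI$. Then $X'$ is the blowup of $I\cO_Z$, and also of $\q_i\cO_{X_i}$. If $w$ were regular at every point of $X'$ over $\xi_i$, then properness and (D3) would make it regular at $\xi_i$. So $w$ is not regular at some $\xi_{i+1}\in X'$ over $\xi_i$, and this point has codimension one by (D1). Let $B_{i+1}$ be the local ring of $Z$ at the image of $\xi_{i+1}$, and take $\q_{i+1}$ from Lemma~\ref{lem.param}(b). By Lemma~\ref{lem.param}(a) we have $w\in I^{e-1}\omega_{B_{i+1}}$.

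\emph{The contradiction.} The finite sets of generic points of the rings $\cO_{X_i,\xi_i}$ decrease with $i$, so they have a common member $\eta$. The images of these rings in $\kappa(\eta)$ form an increasing sequence of local domains, each dominating the previous one. Choose a valuation ring $V$ of $\kappa(\eta)$ dominating their union. By Krull-Akizuki, $V$ is a discrete valuation ring and $\kappa(V)$ is finite over $\kappa(\xi_0)$.

The pairs $(B_i,\q_i)$ form a chain. Apply Lemma~\ref{lem.chain} with $\fb=B_0$, $\fc=0$ and $s=\ell(B_0/\q_0)$. Every unit of $V$ is a ratio of elements of $B_0$, so $\kappa(V)$ is algebraic over $\kappa_\infty$. It has finite transcendence degree over $\kappa_0$, so it is algebraic over some $\kappa_i$. Then $\kappa(\xi_i)$ is algebraic over $\kappa_i$, and (D1) gives $\dim B_i=1$. We have seen that this is impossible.
\end{proof}

Here is our replacement for a splitting of $R\to\RG(Y,\cO_Y)$.

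\begin{proposition}\label{prop.factor}
Let $(R,\m)$ be complete with infinite residue field, let $I\subseteq\m$, and let $N\neq0$ be finitely generated of dimension $d$ and multiplicity $e$. Put $Q=K^d(N)$ and $G=I^{e-1}Q$, and assume $I^eQ\neq0$. Then $d\geq1$, and $G$ is a module over an unmixed $d$-dimensional quotient $B$ of $R$ in which $I$ contains a nonzerodivisor. Moreover, if $X$ is the blowup of $IB$, the restriction of $\iota_N$ to $G$ factors as
\[
G\to\RG(X,G_X)\to\bD(N)[-d].
\]
\end{proposition}
\begin{proof}
By associativity, $e=\sum_\eta\ell(Q_\eta)e(R/\eta)$, the sum being over the associated primes of $Q$. Write $e=e_0+e_1$, where $e_0$ is the contribution of the primes containing $I$. Put $Q'=I^{e_0}Q$, which is nonzero. We have $Q'_\eta=0$ if $\eta\supseteq I$ and $Q'_\eta=Q_\eta$ otherwise. So $Q'$ is unmixed of dimension $d$ and multiplicity $e_1\geq1$. The ring $B=R/\Ann Q'$ has the same associated primes as $Q'$, and none of them contains $I$. In particular $d\geq1$.

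Let $\langle\,,\rangle\colon Q'\otimes N\to\omega_B$ be the pairing attached to $\iota_N|_{Q'}$. Take a nonzero value $w=\langle q,u\rangle$ and put $B'=B/\Ann(w)\cong Bw$. This is a submodule of $\omega_B$, so it is unmixed of dimension $d$ and $IB'$ contains a nonzerodivisor. It is also a quotient of $Bq\subseteq Q'$, so $e(B')\leq e_1$. Now $w\in\Hom_B(B',\omega_B)=\omega_{B'}$, and the blowup $X'$ of $IB'$ is a closed subscheme of $X$. Theorem~\ref{thm.key} and the compatibility of traces with composition give $I^{e_1-1}w\subseteq W_{X'}\subseteq W_X$. Since $G=I^{e_1-1}Q'$, Lemma~\ref{lem.dual} applies.
\end{proof}

\section{Buchsbaum-Eisenbud complexes and effective Artin-Rees}

In this section we prove Theorem B and parts (b) and (c) of the Main Theorem. The ring $(R,\m)$ is Noetherian local. All statements are trivial for the unit ideal, so ideals are assumed proper. Let $R'$ be the completion of $R[T]_{\m R[T]}$. It is faithfully flat over $R$ and has infinite residue field. Base change from $\widehat R$ to $R'$ commutes with $\bD$ and preserves dimension and multiplicity, so it preserves $\beta$ and $\epsilon$.

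\subsection{Two towers of complexes}
The Buchsbaum-Eisenbud complex $L^k(T_1,\dots,T_m)$ is an $\mathbb N^m$-graded free resolution of $\mathbb Z[\underline T]/(\underline T)^k$ of length $m$, see \cite{BE} and \cite[Section 2.2]{MMRS}. Its term in homological degree $0$ is $\mathbb Z[\underline T]$, and its term in degree $i\geq1$ is generated in total degree $k+i-1$. For $n\leq m$, the basis elements with multidegree in $\mathbb N^n\times0$ span the subcomplex extended from $L^k(T_1,\dots,T_n)$. Fix multigraded maps $\tau\colon L^{k+1}\to L^k$ that are the identity in degree $0$. They preserve these subcomplexes, and in degrees $i\geq1$ their entries are linear forms. The complex $L^k(\uf)$ is obtained by substituting $f_j$ for $T_j$.

We will use the main theorem of \cite{MMRS} in the following form, obtained by tensoring their statement for $\cO_X$ with $\cF$.

\begin{theorem}[{\cite[Theorem 2.2 and Remark 2.4]{MMRS}}]\label{thm.MMRS}
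Let $X$ be an $R$-scheme with $(f_1,\dots,f_n)\cO_X=\cO_X(-E)$ for an effective Cartier divisor $E$, and let $\cF$ be quasi-coherent. Then $\cF(-(n+k-1)E)\to L^k(\uf)\otimes\cF$ is zero in $D(X)$.
\end{theorem}

Now fix ideals $J=(f_1,\dots,f_n)\subseteq I=(f_1,\dots,f_m)\subseteq\overline J$. Let $(F^k,\tau)_{k\geq1}$ be either of the towers
\[
F^k=L^k(f_1,\dots,f_m)\qquad\text{or}\qquad F^k=L^k(f_1,\dots,f_m)/L^k(f_1,\dots,f_n).
\]
For a map $\phi\colon\sC\to\sC'$ in $D(R)$, let $\gamma(\phi)$ be the least $h\geq0$, or $\infty$, such that
\[
\tau^h\otimes\phi\colon H_i(F^{k+h}\otimes\sC)\to H_i(F^k\otimes\sC')
\]
is zero for all $i,k\geq1$. Put $\gamma(\sC)=\gamma(\mathrm{id}_\sC)$. The value of $\gamma$ on a composition is at most its value on either factor, and $\gamma(\sC[-j])\leq\gamma(\sC)$ for $j\geq0$. For an exact triangle $\sC'\xrightarrow{\phi}\sC\xrightarrow{\psi}\sC''\xrightarrow{+1}$ we have
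\begin{equation}\label{eq.subadd}
\gamma(\sC)\leq\gamma(\phi)+\gamma(\psi)\leq\gamma(\sC')+\gamma(\sC'').
\end{equation}
Indeed, after $\gamma(\psi)$ steps down the tower a class comes from $\sC'$, and after $\gamma(\phi)$ more steps it vanishes.

\begin{lemma}\label{lem.ghost}
Let $B$ be a quotient of $R$ of dimension $d\geq1$, let $X$ be the blowup of $IB$, with exceptional divisor $E$, and let $\cF$ be a coherent sheaf on $X$ without $E$-torsion. Then $\gamma(\RG(X,\cF))\leq d$.
\end{lemma}
\begin{proof}
We first show that $\tau\colon\mathcal H_i(F^{k+1}\otimes\cF)\to\mathcal H_i(F^k\otimes\cF)$ is zero for $i\geq1$. Since $I\subseteq\overline J$, the charts of $f_1,\dots,f_n$ cover $X$. On the chart of $t=f_j$ write $f_l=tu_l$ for all $l$, so that $u_j=1$. The complexes $F^k(\underline u)$, formed with $\underline u$ in place of $\uf$, are split exact. Let $z$ be a cycle of degree $i\geq1$ in $F^{k+1}(\uf)\otimes\cF$. The differentials are homogeneous and $t$ is a nonzerodivisor on $\cF$, so $z$ is also a cycle for $\partial(\underline u)$. Hence $\tau(\underline u)z=\partial(\underline u)z'$ for some $z'$. Both matrices in this equation are linear. Multiplying by $t$ gives $\tau(\uf)z=\partial(\uf)z'$, as claimed.

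The fibers of $X\to\Spec B$ have dimension less than $d$, so $H^p(X,-)=0$ on coherent sheaves for $p\geq d$. By the hypercohomology spectral sequence, $H_i(F^k\otimes\RG(X,\cF))$ has a functorial filtration whose quotients are subquotients of $H^p(X,\mathcal H_{i+p}(F^k\otimes\cF))$ for $0\leq p<d$. If $i\geq1$, then $\tau$ is zero on each quotient, and so $\tau^d$ is zero.
\end{proof}

\subsection{The effective Artin-Rees theorem}
Let $R$ be complete and $M\neq0$ finitely generated of dimension $d$. Truncation gives a triangle
\begin{equation}\label{eq.tri1}
K^d(M)\xrightarrow{\ \iota_M\ }\bD(M)[-d]\to\sC_M\xrightarrow{+1},
\end{equation}
where $\sC_M$ is an iterated extension of the complexes $K^j(M)[j-d]$ for $j<d$. Applying $\bD(-)[-d]$, we obtain
\begin{equation}\label{eq.tri2}
\Phi_M\to M\xrightarrow{\ \psi_M\ }\bD(K^d(M))[-d]\xrightarrow{+1},
\end{equation}
where $\Phi_M$ is an iterated extension of the complexes $\bD(K^j(M))[-j]$ for $j<d$.

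\begin{theorem}\label{thm.gamma}
With this notation, $\gamma(M)\leq\beta(M)$ and $\gamma(\bD(M)[-d])\leq\beta(M)$.
\end{theorem}
\begin{proof}
Passing to $R'$, we may assume the residue field is infinite. We claim that for every $N$ of dimension $d$ and multiplicity $e$,
\begin{equation}\label{eq.iota}
\gamma(\iota_N)\leq e+\max\{d,1\}-1.
\end{equation}
Let $Q=K^d(N)$. In positive degrees the entries of $\tau$ lie in $I$. So if $I^eQ=0$, then $\gamma(\iota_N)\leq\gamma(Q)\leq e$. Otherwise let $G=I^{e-1}Q$. The map $\tau^{e-1}$ sends a cycle of positive degree in $F^{k+d+e-1}\otimes Q$ to a cycle in $F^{k+d}\otimes G$. By Proposition~\ref{prop.factor} and Lemma~\ref{lem.ghost} we have $\gamma(\iota_N|_G)\leq d$. This proves \eqref{eq.iota}.

We now prove both assertions together by induction on $d$. Since $\dim K^j(M)\leq j$, the inductive hypothesis and \eqref{eq.subadd} give $\gamma(\sC_M)\leq\epsilon(M)$ and $\gamma(\Phi_M)\leq\epsilon(M)$. (Both complexes are zero if $d=0$.) The bound for $\bD(M)[-d]$ follows from \eqref{eq.subadd}, \eqref{eq.tri1} and \eqref{eq.iota}. The source of $\psi_M$ is a module and its target lives in cohomological degrees $\geq0$, so $\psi_M$ factors through $\iota_N$ for $N=K^d(M)$. This $N$ has dimension $d$ and multiplicity $e(M)$. The bound for $M$ therefore follows in the same way from \eqref{eq.tri2}.
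\end{proof}

\begin{corollary}\label{cor.AR}
Let $Q$ be a finitely generated module over a Noetherian local ring, let $h=\beta(Q)$, and let $k\geq1$.
\begin{enumerate}[\rm(a)]
\item If $N\subseteq M$ and $M/N\cong Q$, then $I^{k+h}M\cap N\subseteq I^kN$ for every ideal $I$.
\item $(\overline J)^{k+h}Q\subseteq J^kQ$ for every ideal $J$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm.gamma} and faithful flatness of completion, $\gamma(Q)\leq h$ for both towers. The first tower (with $J=I$) and the second (with $I=\overline J$) give, respectively, exact sequences
\[
H_1(F^k\otimes Q)\to N/I^kN\to M/I^kM,\qquad H_1(F^k\otimes Q)\to Q/J^kQ\to Q/I^kQ,
\]
compatible with $\tau$. In each case, the kernel of the second map at level $k+h$ therefore maps to zero at level $k$. These are the two assertions.
\end{proof}

\begin{remark}\label{rem.hdeg}
The homological degree is defined by $\hdeg(M)=e(M)+\sum_{j<d}\binom{d-1}{j}\hdeg(K^j(M))$. Induction on $d$ gives $\beta(M)\leq\max\{d,1\}\hdeg(M)$. Hence $\beta(K^j(M))\leq\binom{d-1}j\hdeg(K^j(M))$ for $j\leq d-2$. A second induction, applied to the term $j=d-1$, gives $\beta(M)\leq\hdeg(M)+\binom d2$.
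\end{remark}

\subsection{Cohen-Macaulay rings and sharpness}

\begin{theorem}\label{thm.sharp}
Let $M$ be a Cohen-Macaulay module of multiplicity $e$ over a Noetherian local ring $R$, let $J=(f_1,\dots,f_n)\subseteq I\subseteq\overline J$, and let $n,k\geq1$. Then the map $I^{n+k+e-2}M\to L^k(\uf)\otimes M$ is zero in $D(R)$. In particular $I^{n+k+e-2}M\subseteq J^kM$.
\end{theorem}
\begin{proof}
The module of maps from a finitely generated module to a bounded complex commutes with flat base change, so we may replace $R$ by $R'$. If $I^eM=0$, the source is zero. Otherwise put $d=\dim M$ and $N=K^d(M)$. Since $M$ is Cohen-Macaulay, $M=K^d(N)$ and $\iota_N$ is an isomorphism. By Proposition~\ref{prop.factor}, the inclusion of $G=I^{e-1}M$ in $M$ factors through $\RG(X,G_X)$, and $J\cO_X=I\cO_X=\cO_X(-E)$. So the map in question factors as
\[
I^{n+k-1}G\to\RG\big(X,G_X(-(n+k-1)E)\big)\to L^k(\uf)\otimes\RG(X,G_X)\to L^k(\uf)\otimes M.
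\]
The middle arrow is zero by Theorem~\ref{thm.MMRS}. Taking $H_0$ gives the containment.
\end{proof}

In the examples, $\Bbbk$ is any field.

\begin{example}\label{ex.mult}
Let $R=\Bbbk[[y_1,\dots,y_n,w]]/(w^e)$ and $J=(y_1^n,\dots,y_n^n)$. Both $w$ and $z=y_1\cdots y_n$ lie in $\overline J$. The monomial $y_1^{n(k-1)}z^{n-1}w^{e-1}$ lies in $(\overline J)^{n+k+e-3}$ but not in $J^k$. So Theorem~\ref{thm.sharp} is optimal for all $n,k,e$.
\end{example}

\begin{example}\label{ex.AR}
This is a variation on an example of Wang \cite{Wan}. Let $M=R=\Bbbk[[x,y_1,\dots,y_d]]$ and $N=x^eR$, with $d,e\geq1$. Put
\[
a=de,\quad z=y_1\cdots y_{d-1}y_d^{a-d+1},\quad \fa=(y_1^a,\dots,y_d^a),\quad I=\fa+(z-x).
\]
Since $z^a\in\fa^a$, the element $(z^a-(z-x)^a)^e=x^eu$ lies in $I^{ae}\cap N$. The substitution $x=z$ sends $I$ to $\fa$ and $u$ to $z^{(a-1)e}$, whose $\fa$-adic order is
\[
ae-(d-1)\lceil e/a\rceil-\lceil e(a-d+1)/a\rceil=ae-(d+e-1).
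\]
Hence $I^{ae}\cap N\not\subseteq I^{ae-(d+e-2)}N$. So the number $d+e-1$ in Theorem B is optimal for all $d,e$.
\end{example}

\section{Integral closures of powers in reduced rings}

In this section we prove part (a) of the Main Theorem and Corollary A.

\subsection{An inequality for Rees valuations}
The Rees valuations of a nonzero proper ideal in a complete local domain are the orders of vanishing along the components of the exceptional divisor of its normalized blowup \cite[Chapter 10]{SH}.

\begin{proposition}\label{prop.rees}
Let $(A,\m,\kappa)$ be a complete local domain of dimension $d\geq1$. Let $\fc\subseteq\fb$ be ideals with $\fb\neq0$, and suppose $\ell(\fb/(\fc+(\ux)\fb))\leq s<\infty$ for some $\ux=x_1,\dots,x_{d-1}\in\m$. Then
\[
v(\fc)\leq v(\fb)+s\,v(I)
\]
for every nonzero proper ideal $I$ and every Rees valuation $v$ of $I$.
\end{proposition}
\begin{proof}
First let $I$ be $\m$-primary, and let $V$ be the valuation ring of $v$. If $(\ux)=0$, then $\m^s\fb\subseteq\fc$ and we are done. Otherwise we build a chain inside $V$, starting from $B_0=A$, $\q_0=(\ux)$ and $a_0=d-1$. Suppose $\q_i$ has $a_i\geq1$ generators, and let $t$ be one of least value. Let $B_{i+1}$ be the localization of $B_i[\q_i/t]$ at the center of $v$. Then $B_{i+1}/\m_iB_{i+1}$ is a quotient of a local ring of $\mathbb A^{a_i-1}_{\kappa_i}$, so its maximal ideal has $a_i-1-\trdeg(\kappa_{i+1}/\kappa_i)\geq0$ generators. Let $\q_{i+1}$ be generated by $t$ and lifts of these. It has $a_{i+1}=a_i-\trdeg(\kappa_{i+1}/\kappa_i)\geq1$ generators. It follows that $\trdeg(\kappa_\infty/\kappa)\leq d-2$.

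On the other hand, $\kappa(V)$ has transcendence degree $d-1$ over $\kappa$. The normalized blowup is finite over the blowup, so $\kappa(V)$ is algebraic over the field generated over $\kappa$ by the residues of the ratios $f/g$ with $f,g\in I$ and $v(f)=v(g)=v(I)$. One of these residues is therefore transcendental over $\kappa_\infty$, and Lemma~\ref{lem.chain} gives the inequality.

Now let $I$ be arbitrary. Let $\overline A$ be the normalization of $A$, let $Y$ be the normalized blowup, with $I\cO_Y=\cO_Y(-E)$, and let $E_v$ be the component belonging to $v$. Put $b=v(\fb)+s\,v(I)+1$ and suppose $v(\fc)\geq b$. For $m\gg0$ the sheaf $\cO_Y(bE_v-mE)\subseteq\cO_Y$ is globally generated, so it has a section $u\in\overline A$ with $v(u)=m\,v(I)-b$. Then $u\fc\subseteq\overline{I^m\overline A}$.

Let $I_l=I+\m^l$. For each Rees valuation $w$ of $I_l$, the first case gives
\[
w(u\fb)\geq w(u\fc)-s\,w(I_l)\geq(m-s)\,w(I_l).
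\]
So $u\fb$ is integral over $(I^{m-s}+\m^l)\overline A$ for every $l$. In a Noetherian local ring, integral dependence is detected by discrete valuations centered at the maximal ideal \cite[Section 6.8]{SH}. Hence $u\fb$ is integral over $I^{m-s}\overline A$. This contradicts $v(u\fb)=(m-s)v(I)-1$.
\end{proof}

\subsection{The \BS{} theorem}

\begin{theorem}\label{thm.reduced}
Let $R$ be a Noetherian local ring whose completion is reduced and equidimensional of dimension $d\geq1$, and let $s\geq\sigma(R)$ be an integer. For $J=(f_1,\dots,f_n)$ and $n,k\geq1$ we have
\[
\overline{J^{\,n+k-1+s+\epsilon(R)}}\subseteq J^k.
\]
\end{theorem}
\begin{proof}
We may assume $R$ is complete and $J\subseteq\m$. We may also assume $J$ contains a nonzerodivisor. Indeed, choose $g\in\m$ lying in exactly those minimal primes that do not contain $J$. The ideal $J_l=(f_1+g^l,f_2,\dots,f_n)$ contains a nonzerodivisor, and it contains $J$ modulo each minimal prime. So $\overline{J^m}\subseteq\overline{J_l^m}$ for all $m$, while $\bigcap_lJ_l^k\subseteq\bigcap_l(J^k+\m^l)=J^k$.

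Let $Y=\Proj\bigoplus_m\overline{J^m}$. This algebra is finite over the Rees algebra of $J$, so $Y$ is the blowup of some $\overline{J^m}$. Write $J\cO_Y=\cO_Y(-E)$. Then $\overline{J^m}\cO_Y=\cO_Y(-mE)$ for all $m$. We claim that
\begin{equation}\label{eq.disc}
\overline{J^s}\,\omega_R\subseteq W_Y.
\end{equation}
By (D2) we can check this at points $\xi\in Y$ of codimension one, and only $\xi\in E$ matters. The sheaf $\cO_Y$ is integrally closed in the sheaf of functions on $Y\setminus E$, so $V=\cO_{Y,\xi}$ is a discrete valuation ring. Its valuation $v$ is a Rees valuation of $J(R/\eta)$ for a minimal prime $\eta$. Identify $(\omega_R)_\eta$ with $\kappa(\eta)$ in such a way that the image of $\omega_R$ is an ideal $\fb\subseteq R/\eta$, and let $\fc$ be the image of $W_Y$. By the definition of $\sigma$, Proposition~\ref{prop.rees} applies. It gives $\overline{J^s}\,\fb\subseteq\fc V\subseteq\omega_{Y,\xi}$, which proves \eqref{eq.disc}.

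By \eqref{eq.disc} and Lemma~\ref{lem.dual}, the restriction of $\psi_R\colon R\to\bD(\omega_R)[-d]$ to $\overline{J^s}$ factors through $\RG(Y,\cO_Y(-sE))$. Put $k'=k+\epsilon(R)$ and let $u\in\overline{J^{n+k'-1+s}}$. Theorem~\ref{thm.MMRS}, with $\cF=\cO_Y(-sE)$, shows that $u$ maps to zero in $H_0(L^{k'}(\uf)\otimes\bD(\omega_R)[-d])$. By \eqref{eq.tri2}, the class of $u$ in $R/J^{k'}$ comes from
\[
H_0(L^{k'}(\uf)\otimes\Phi_R)=H_1(L^{k'}(\uf)\otimes\Phi_R[1]).
\]
Now $\Phi_R[1]$ is an iterated extension of the complexes $\bD(K^j(R))[-(j-1)]$ for $j<d$. As $R$ is unmixed, $\dim K^j(R)\leq j-1$ for these $j$. Hence $\gamma(\Phi_R[1])\leq\epsilon(R)$ by Theorem~\ref{thm.gamma}, and the class of $u$ in $R/J^k$ is zero.
\end{proof}

\subsection{Curve sections}
It remains to bound $\sigma$. Let $(A,\m)$ be complete, reduced and equidimensional of dimension $d\geq1$. Let $\ux=x_1,\dots,x_a\in\m$ with $a<d$, let $\Kos$ be the Koszul complex on $\ux$, and let $S$ be a regular ring that is a finite $A/(\ux)$-algebra. The natural maps $\Kos\to A[a]$ and $\Kos\to S$ induce
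\begin{equation}\label{eq.rho}
\omega_A/(\ux)\omega_A\xrightarrow{\ \rho\ }H^{a-d}(\bD\Kos)\xleftarrow{\ \theta\ }H^{a-d}(\bD S).
\end{equation}
Put $U=\ker\rho\oplus\big(\im\rho/(\im\rho\cap\im\theta)\big)$.

\begin{proposition}\label{prop.restrict}
For all $\underline z=z_1,\dots,z_{d-1-a}\in\m$ we have $\sigma(A)\leq\ell(U/(\underline z)U)$.
\end{proposition}
\begin{proof}
Fix a blowup $Y$. It suffices to prove that $\im\theta\subseteq\rho(W_Y)$, for then $\omega_A/(W_Y+(\ux)\omega_A)$ is an extension of quotients of the two summands of $U$. For this we may treat the local factors of $S$ separately, so assume $S$ is local. By local duality, we must show that a class $\zeta\in H^{d-a}_\m(\Kos)$ which vanishes in $H^d_\m(\RG(Y,\cO_Y))$ also vanishes in $H^{d-a}_\m(S)$.

We use complexes $\cB\in D(A)$ and $\cB_S\in D(S)$, with maps $A\to\cB\to\cB_S$ and $S\to\cB_S$ compatible with $A\to S$, such that
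\begin{enumerate}[(i)]
\item $A\to\cB$ factors through $\RG(Y,\cO_Y)$;
\item $H^i_\m(\cB)=0$ for $i<d$;
\item $S\to\cB_S$ is injective on local cohomology.
\end{enumerate}
In residue characteristic $p>0$, let $\cB$ and $\cB_S$ be the $p$-adic completions of $\prod_\eta(A/\eta)^+$ and $S^+$, where $\eta$ runs over the minimal primes. The map $A\to S$ extends to these rings, and (i) is shown in \cite[Sections 4.2 and 4.3]{MMRS}. For a complete local domain of residue characteristic $p$, the $p$-adic completion of the absolute integral closure is a balanced big Cohen-Macaulay algebra \cite{HH,Bha20}. This gives (ii). It also makes $\cB_S$ faithfully flat over the regular ring $S$, which gives (iii).

In residue characteristic zero, let $Y'\to Y$ be a resolution of singularities, $\cB=\RG(Y',\cO_{Y'})$ and $\cB_S=\RG(Y'\times_AS,\cO)$. Then (i) is clear. Property (ii) is dual to the Grauert-Riemenschneider vanishing $H^i(Y',\omega_{Y'})=0$ for $i>0$, proved in this generality in \cite{Mur}. Finally (iii) holds because $S\to\RG(Z,\cO_Z)$ splits whenever $S$ is regular and $Z\to\Spec S$ is proper and surjective \cite{Bha18}.

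The kernel of $\Kos\to A[a]$ is a free complex in homological degrees $0,\dots,a-1$. So $H^{d-a}_\m(\Kos\otimes\cB)\to H^d_\m(\cB)$ is injective by (ii). By (i), $\zeta$ therefore vanishes in $H^{d-a}_\m(\Kos\otimes\cB)$. The maps $\Kos\otimes\cB\to S\Lo_A\cB\to\cB_S$ show that it vanishes in $H^{d-a}_\m(\cB_S)$, and (iii) finishes the proof.
\end{proof}

\begin{corollary}\label{cor.delta}
We have $\sigma(A)<\infty$. If $A$ is Cohen-Macaulay and $C=A/(x_1,\dots,x_{d-1})$ is reduced of dimension one, then $\sigma(A)\leq\ell(\overline C/C)$.
\end{corollary}
\begin{proof}
For the second assertion take $a=d-1$ and $S=\overline C$. Then $\rho$ is an isomorphism onto $\omega_C$, and $U=\omega_C/\omega_{\overline C}$ is Matlis dual to $\overline C/C$.

For the first, we use the local Bertini theorem \cite{Fle,Tri}: given finitely many non-maximal primes of a Noetherian local ring, some $x\in\m$ avoids them and satisfies $x\notin\p^{(2)}$ for all $\p\neq\m$. Apply it $d-1$ times, each time avoiding the non-maximal generic points of the ring and of its singular locus. We get $\ux$ such that $A/(\ux)$ has dimension one and is regular away from $\m$. Let $S$ be the normalization of its reduction. At the non-maximal primes containing $\ux$, this sequence is a regular system of parameters of $A$, so $\rho$ and $\theta$ are isomorphisms there. Thus $U$ has finite length.
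\end{proof}

Corollary A follows from this and Theorem~\ref{thm.reduced}, since a local ring is reduced if its quotient by a regular sequence is reduced.

\begin{example}\label{ex.delta}
Let $R=\Bbbk[[t^2,t^{2\delta+1},y_2,\dots,y_n]]$. The curve $R/(y_2,\dots,y_n)$ has delta invariant $\delta$. Put
\[
J=(t^2,y_2^{2n},\dots,y_n^{2n}),\qquad u=t^{2(k+\delta)-1}(y_2\cdots y_n)^{2n-1}.
\]
Give $t$ weight $1/2$ and each $y_i$ weight $1/(2n)$. Then $u$ has weight at least $n+k+\delta-2$, so $u\in\overline{J^{n+k+\delta-2}}$. But $R$ is free over $\Bbbk[[t^2,y_2,\dots,y_n]]$ on $1$ and $t^{2\delta+1}$, and comparing coefficients shows that $u\notin J^k$. So Corollary A is optimal for all $n,k,\delta$. It also follows that $\sigma(R)=\delta$, so Theorem~\ref{thm.reduced} is optimal for these rings.
\end{example}

\section{Uniform Artin-Rees and uniform \BS{} in J-2 rings}

In this section we globalize the local bounds. By Noetherian induction, a function on $\Spec R$ is bounded if, for each prime $P$, it is bounded on a nonempty open subset of $V(P)$. In that case we say it is bounded \emph{generically along $P$}.

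We need a theorem of Lyu \cite{Lyu}: if a Noetherian ring $R$ is $I$-adically complete and $R/I$ has a dualizing complex, then so does $R$. Suppose $R/P$ is regular of finite dimension. Then the $P$-adic completion of $R$ has a dualizing complex. It has the same quotient $R/P$, and the same completed local rings at the primes of $V(P)$.

\begin{proposition}\label{prop.generic}
Let $R$ be Noetherian of finite dimension, and let $P$ be a prime such that $R/P$ is regular on a nonempty open set. For every finitely generated module $Q$, the function $\p\mapsto\beta(Q_\p)$ is bounded generically along $P$.
\end{proposition}
\begin{proof}
After inverting an element outside $P$ and completing along $P$, we may assume that $R/P$ is regular and that $R$ has a dualizing complex $\omega^\bullet$. Only finitely many modules $G$ arise from $Q$ by at most $\dim R$ applications of functors $\Ext^i_R(-,\omega^\bullet)$. Unwinding the recursion, $\beta(Q_\p)$ is a sum of at most $2^{\dim R}$ terms, each at most $e(G_\p)+\dim R$ for one of these $G$. So it suffices to bound $e(G_\p)$ generically along $P$.

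This is clear if $G_P=0$. Otherwise, by generic freeness, we may assume that every $P^jG/P^{j+1}G$ is locally free over $R/P$, say of rank $r_j$. Let $\p\supseteq P$ and $c=\dim(R/P)_\p$. Filtering by the images of the modules $P^jG$ gives
\[
\ell(G_\p/\p^{m+1}G_\p)\leq\sum_{j=0}^m r_j\binom{m-j+c}{c}.
\]
For large $m$ the right side is a polynomial of degree $c+\dim G_P$ with normalized leading coefficient $e(G_P)$. Since $\dim G_\p\geq c+\dim G_P$, we conclude that $e(G_\p)\leq e(G_P)$.
\end{proof}

\begin{theorem}[Uniform Artin-Rees]\label{thm.UAR}
Let $R$ be a Noetherian ring of finite dimension such that $R/P$ is regular on a nonempty open set for every prime $P$, for instance a J-2 ring of finite dimension. Let $N\subseteq M$ be finitely generated modules. Then $h=\sup_\p\beta((M/N)_\p)$ and $h'=\sup_\p\beta(R_\p)$ are finite, and for all ideals $I$ and all $k\geq1$,
\[
I^{k+h}M\cap N\subseteq I^kN\qquad\text{and}\qquad(\overline I)^{k+h'}\subseteq I^k.
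\]
\end{theorem}
\begin{proof}
Finiteness follows from Proposition~\ref{prop.generic}. The containments can be checked locally, where they are Corollary~\ref{cor.AR}.
\end{proof}

\begin{corollary}\label{cor.Tor}
With $R$ and $h'$ as above, put $c=(\dim R+1)h'$. The map
\[
\Tor_i^R(M,R/I^{k+c})\to\Tor_i^R(M,R/I^k)
\]
is zero for all modules $M$, all ideals $I$, all $k\geq1$ and all $i>\dim R$.
\end{corollary}
\begin{proof}
We may assume $R$ is complete local of dimension $d$ with infinite residue field, and $I$ is proper. If $d=0$, then $I^{h'}=0$ and we are done. Otherwise let $J=(f_1,\dots,f_d)$ be a reduction of $I$. By Theorem~\ref{thm.gamma}, $\tau^{h'}$ is zero on the positive homology of the tower $L^k(\uf)$. A composition of $d$ maps that vanish on homology, between complexes with homology in degrees $1,\dots,d$, is zero \cite[Lemma 3.2]{Bha12}. Hence $L^{k+dh'}(\uf)\to L^k(\uf)$ factors through $R/J^{k+dh'}$. Since $I^{k+c}\subseteq J^{k+dh'}$, the surjection $R/I^{k+c}\to R/I^k$ factors in $D(R)$ through $L^k(\uf)$, a free complex of length $d$.
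\end{proof}

\begin{theorem}[Uniform \BS]\label{thm.UBS}
Let $R$ be a J-2 ring. There is an $h$ such that $\overline{I^{k+h}}\subseteq I^k$ for all ideals $I$ and all $k\geq1$ if and only if $\dim R<\infty$ and $\widehat{R_\p}$ is reduced for every prime $\p$.
\end{theorem}
\begin{proof}
Suppose $h$ exists. Then $\dim R<\infty$ by \cite[Remark 5.5]{MMRS}. The nilradical of $\widehat{R_\p}$ lies in $\overline{\p^{k+h}}\widehat{R_\p}\subseteq\p^k\widehat{R_\p}$ for every $k$, so it is zero.

For the converse, let $b(A)$ be the least such $h$, or $\infty$, for a local ring $A$. It does not decrease under faithfully flat extension. Fix a prime $P$. We must bound $b(R_\p)$ generically along $P$.

\emph{Step 1: reduction to a domain with a dualizing complex.} Invert an element outside $P$ so that $R/P$ is regular, and complete along $P$. Now $R$ has a dualizing complex, $R/P$ is regular and J-2, and $\widehat{R_\p}$ is reduced for $\p\supseteq P$. These are the only properties we will use. Every maximal ideal contains $P$, so $R$ is reduced and embeds in $R_1=\prod_\eta R/\eta$, the product over the minimal primes. By Corollary~\ref{cor.AR}(a),
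\[
b(R_\p)\leq\max_{\eta\subseteq\p}b((R/\eta)_\p)+\beta((R_1/R)_\p).
\]
The last term is bounded generically along $P$, and generically only the $\eta\subseteq P$ occur. For these, $R/\eta$ inherits the listed properties, since $\widehat{R_\p}/\eta\widehat{R_\p}$ embeds in the reduced ring $\widehat{R_\p}\otimes_RR_\eta$. So we may assume $R$ is a domain. It is universally catenary, so its completed local rings are equidimensional. If $P=0$, then $R$ is regular and \cite{LS} applies. Assume from now on that $P$ has height $r\geq1$.

\emph{Step 2: reduction to bounding $\sigma$.} Let $B=R[T_1,\dots,T_r]$ and $\fP=PB$. For $\p\supseteq P$ of height $d$, let $A$ be the completion of $B_{\p B}$. It is faithfully flat over $R_\p$, reduced, and equidimensional of dimension $d$. Its residue field is infinite, so each ideal has a reduction with $d$ generators. By Theorem~\ref{thm.reduced},
\[
b(R_\p)\leq b(A)\leq d-1+\sigma(A)+\epsilon(R_\p).
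\]
By Proposition~\ref{prop.generic}, it remains to bound $\sigma(A)$. In doing so we may invert elements of $B\setminus\fP$, because such an element lies outside $\p B$ for all $\p$ in a nonempty open subset of $V(P)$. We refer to this as shrinking.

\emph{Step 3: a generic curve section at $P$.} Let $y_1,\dots,y_r\in P$ be parameters of $R_P$, and put $x_j=y_j-T_jy_r$ for $1\leq j<r$. The surjection
\[
B/(\ux)\to B'=R[y_1/y_r,\dots,y_{r-1}/y_r][T_r]
\]
becomes an isomorphism after inverting $y_r$. Also $\ux,y_r$ is a system of parameters of $B_\fP$. So $B'_\fP$ is a one-dimensional local domain, exactly one prime $\mathfrak r\subsetneq\fP$ contains $\ux$, and $\ux$ is a regular system of parameters of $B_{\mathfrak r}$.

By a theorem of Rees \cite[Section 9.2]{SH}, finitely generated birational algebras over the analytically unramified ring $R_P$ have finite normalization. Hence there is a finite birational $B'$-algebra $S$ such that $S_\fP$ is the normalization of $B'_\fP$, a semilocal principal ideal domain. Let $\mathfrak n=\sqrt{\fP S}$. After shrinking, $\mathfrak n$ is principal. The ring $S/\mathfrak n$ is of finite type over the J-2 ring $R/P$, it is finite over $B/\fP$, and $(S/\mathfrak n)_\fP$ is a product of fields. So after shrinking again, $S/\mathfrak n$ is regular. Then $S$ is regular at all primes containing $\fP$, and so $S\otimes_BA$ is regular.

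\emph{Step 4: the bound.} Let $\omega^\bullet$ be a dualizing complex of $B$ whose lowest cohomology $\omega_B$ is in degree zero. Consider the maps
\[
\omega_B/(\ux)\omega_B\xrightarrow{\ \rho\ }\Ext_B^{r-1}(\Kos(\ux;B),\omega^\bullet)\xleftarrow{\ \theta\ }\Ext_B^{r-1}(S,\omega^\bullet)
\]
and the module $U_B=\ker\rho\oplus\big(\im\rho/(\im\rho\cap\im\theta)\big)$. Their base changes to $A$ are the maps \eqref{eq.rho} and the module $U$ for $S\otimes_BA$. The module $U_B$ is killed by $\ux$, and $\rho$ and $\theta$ are isomorphisms at $\mathfrak r$. So $(U_B)_\fP$ has finite length, say $s$. After shrinking, $U_B$ has a filtration with $s$ quotients, each isomorphic to $B/\fP$. Finally, $A/\fP A$ is regular of dimension $d-r$. Let $\underline z$ lift a regular system of parameters of this ring. Then $\ell(U/(\underline z)U)\leq s$, and Proposition~\ref{prop.restrict} gives $\sigma(A)\leq s$. As $s$ does not depend on $\p$, the proof is complete.
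\end{proof}

\begin{thebibliography}{MMRS26}

\bibitem[AHS15]{AHS} I.~M. Aberbach, A.~Hosry and J.~Striuli, \emph{Uniform Artin-Rees bounds for syzygies}, Adv. Math. 285 (2015).

\bibitem[AH01]{AH} I.~M. Aberbach and C.~Huneke, \emph{$F$-rational rings and the integral closures of ideals}, Michigan Math. J. 49 (2001).

\bibitem[ASS10]{ASS} M.~Andersson, H.~Samuelsson and J.~Sznajdman, \emph{On the Brian\c{c}on-Skoda theorem on a singular variety}, Ann. Inst. Fourier 60 (2010).

\bibitem[Ben70]{Ben} B.~M. Bennett, \emph{On the characteristic functions of a local ring}, Ann. of Math. 91 (1970).

\bibitem[Bha12]{Bha12} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. 148 (2012).

\bibitem[Bha18]{Bha18} B.~Bhatt, \emph{On the direct summand conjecture and its derived variant}, Invent. Math. 212 (2018).

\bibitem[Bha20]{Bha20} B.~Bhatt, \emph{Cohen-Macaulayness of absolute integral closures}, arXiv:2008.08070.

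\bibitem[BS74]{BS} J.~Brian\c{c}on and H.~Skoda, \emph{Sur la cl\^oture int\'egrale d'un id\'eal de germes de fonctions holomorphes en un point de $\mathbb C^n$}, C. R. Acad. Sci. Paris 278 (1974).

\bibitem[BE75]{BE} D.~A. Buchsbaum and D.~Eisenbud, \emph{Generic free resolutions and a family of generically perfect ideals}, Adv. Math. 18 (1975).

\bibitem[CJ24]{CJ} Y.~Cid-Ruiz and J.~Jeffries, \emph{Uniformity in nonreduced rings via Noetherian operators}, arXiv:2404.02057.

\bibitem[DJKN26]{DJKN} A.~De~Stefani, J.~Jeffries, N.~KC and L.~N\'u\~nez-Betancourt, \emph{Regularity is bounded on a quasi-excellent Noetherian scheme}, arXiv:2606.11443.

\bibitem[Die26]{Die} S.~Diembeck, \emph{Birational derived splinters and descendability}, arXiv:2612.10790.

\bibitem[DO89]{DO} A.~J. Duncan and L.~O'Carroll, \emph{A full uniform Artin-Rees theorem}, J. Reine Angew. Math. 394 (1989).

\bibitem[ES76]{ES} P.~Eakin and A.~Sathaye, \emph{Prestable ideals}, J. Algebra 41 (1976).

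\bibitem[EH79]{EH} D.~Eisenbud and M.~Hochster, \emph{A Nullstellensatz with nilpotents and Zariski's main lemma on holomorphic functions}, J. Algebra 58 (1979).

\bibitem[Fle77]{Fle} H.~Flenner, \emph{Die S\"atze von Bertini f\"ur lokale Ringe}, Math. Ann. 229 (1977).

\bibitem[Har66]{Har} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. 20, Springer, 1966.

\bibitem[HH92]{HH} M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen-Macaulay algebras}, Ann. of Math. 135 (1992).

\bibitem[Hun92]{Hun} C.~Huneke, \emph{Uniform bounds in Noetherian rings}, Invent. Math. 107 (1992).

\bibitem[Kov00]{Kov} S.~J. Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. 102 (2000).

\bibitem[LS81]{LS} J.~Lipman and A.~Sathaye, \emph{Jacobian ideals and a theorem of Brian\c{c}on-Skoda}, Michigan Math. J. 28 (1981).

\bibitem[LT81]{LT} J.~Lipman and B.~Teissier, \emph{Pseudorational local rings and a theorem of Brian\c{c}on-Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981).

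\bibitem[LP26]{LP} H.~Luo and T.~Polstra, \emph{Uniform bounds of $F$-signature and effective ideal containments}, arXiv:2611.25974.

\bibitem[Lyu23]{Lyu} S.~Lyu, \emph{Formal lifting of dualizing complexes and consequences}, arXiv:2311.18196.

\bibitem[MMRS26]{MMRS} L.~Ma, P.~M. McDonald, R.~R.G. and K.~Schwede, \emph{The Brian\c{c}on-Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, Forum Math. Pi 14 (2026), e19; arXiv:2510.11540.

\bibitem[MS21]{MS} L.~Ma and K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen-Macaulay algebras}, Duke Math. J. 170 (2021).

\bibitem[Mur25]{Mur} T.~Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, Algebr. Geom. 12 (2025).

\bibitem[Nag62]{Nag} M.~Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem[PV00]{PV} F.~Planas-Vilanova, \emph{The strong uniform Artin-Rees property in codimension one}, J. Reine Angew. Math. 527 (2000).

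\bibitem[Str06]{Str} J.~Striuli, \emph{Strong Artin-Rees property in rings of dimension one and two}, arXiv:math/0607177.

\bibitem[SH06]{SH} I.~Swanson and C.~Huneke, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Ser. 336, Cambridge Univ. Press, 2006.

\bibitem[Szn12]{Szn} J.~Sznajdman, \emph{The Brian\c{c}on-Skoda number of analytic irreducible planar curves}, arXiv:1201.3288.

\bibitem[Tri94]{Tri} V.~Trivedi, \emph{A local Bertini theorem}, Comm. Algebra 22 (1994).

\bibitem[Vas98]{Vas} W.~V. Vasconcelos, \emph{The homological degree of a module}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[Wan97]{Wan} H.-J. Wang, \emph{Some uniform properties of $2$-dimensional local rings}, J. Algebra 188 (1997).

\bibitem[WZ25]{WZ} A.~Wheeler and W.~Zhang, \emph{Remarks on effective uniform Brian\c{c}on-Skoda}, arXiv:2510.04004.

\end{thebibliography}
\end{document}
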